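\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\BB}{\mathcal B}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Ad}{\mathsf{Ad}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\Ball}{\mathsf B}
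\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\Zpar}{Z^{\mathrm{par}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Stiffness of the mapping class group action]
{Stiffness of the mapping class group action on compact character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Sigma$ be a compact orientable surface of negative Euler characteristic and $K$ any compact Lie group. We show that the mapping class group carries a fully supported random walk for which every stationary measure on the $K$-character variety is invariant. So does the monodromy group of every algebraic family of curves. On the flat bundle of character varieties over the moduli space of quadratic differentials, every probability measure invariant under the upper triangular group is $\SL(2,\R)$-invariant. Both results come from an entropy inequality for random diffeomorphisms in any dimension. We deduce that every orbit equidistributes when $K=\SU(2)$ and the genus is positive, and also when $K=\SU(3)$ and $\Sigma$ is a one-holed torus whose boundary holonomy does not have eigenvalue $1$.
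\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be a compact connected oriented surface with genus $g$, $n\geq0$ boundary circles and negative Euler characteristic, and write $\pi=\pi_1(\Sigma)$. The \emph{mapping class group} $\Gamma\subset\Out(\pi)$ is induced by the orientation-preserving homeomorphisms which preserve each boundary circle. For a compact Lie group $K$, it acts on the \emph{character variety}
\[
\M(K):=\Hom(\pi,K)/K .
\]
Prescribing conjugacy classes $\CC=(\CC_1,\dots,\CC_n)$ on the boundary cuts out a closed invariant subset $\M_\CC(K)=\Hom_\CC(\pi,K)/K$, the \emph{relative character variety}.

The ergodic theory of this action began with Goldman \cite{Go97}, who proved that the symplectic measure on $\M_\CC(\SU(2))$ is ergodic. Pickrell and Xia \cite{PX02,PX03} treated general $K$ for $g\geq2$, and Goldman, Lawton and Xia \cite{GLX21} treated $\SU(3)$ on $\Sigma_{1,1}$ for all boundary classes. These theorems describe almost every orbit. Goldman \cite{Go06} also asked about \emph{every} orbit. Orbit closures for $\SU(2)$ were studied by Previte and Xia \cite{PrX02}; see \cite{BM26,CDM26} for recent work on invariant measures in related settings.

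Since $\Gamma$ is not amenable, the statistics of an individual orbit are governed by stationary measures rather than invariant ones. Given a probability measure $\mu$ on $\Gamma$, every limit point $\nu$ of the averages
\begin{equation}\label{eq:averages}
\frac1T\sum_{j=0}^{T-1}\mu^{*j}*\delta_{[\rho]}
\end{equation}
is \emph{$\mu$-stationary}: $\nu=\sum_\gamma\mu(\gamma)\gamma_*\nu$. Following Furstenberg \cite{Fu98}, an action is \emph{$\mu$-stiff} if every stationary probability measure is invariant under the support of $\mu$. Furstenberg proved that $\SL(d,\Z)$ is stiff on the $d$-torus for certain $\mu$ that discretize Brownian motion. General $\mu$ were treated in \cite{BFLM11,BQ11}.

For nonabelian character varieties, the stiffness results that we know of concern real dimension two. They are due to Chung \cite{Ch20} and to Cantat, Dupont and Martin-Baillon \cite{CDM24}, and rest on the work of Brown and Rodriguez Hertz \cite{BR17} and Cantat and Dujardin \cite{CD23} on random dynamics on surfaces.

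We prove the analogue of Furstenberg's theorem for all surfaces and all compact Lie groups. Let $\T$ be the Teichm\"uller space of the interior of $\Sigma$, viewed as a punctured surface, with its complex structure and its Teichm\"uller distance $d$.

\begin{defin}\label{def:F}
A probability measure $\mu$ on $\Gamma$ is a \emph{Furstenberg measure} if for some $\sigma_0\in\T$ it has finite first moment, $\sum_\gamma\mu(\gamma)d(\sigma_0,\gamma\sigma_0)<\infty$, and
\[
\sum_\gamma\mu(\gamma)\,h(\gamma^{-1}\sigma_0)\leq h(\sigma_0)
\]
for every positive pluriharmonic function $h$ on $\T$.
\end{defin}

\begin{thm}\label{thm:stiff}
The group $\Gamma$ is the support of a Furstenberg measure, and so is the monodromy group of any algebraic family of smooth $n$-pointed curves of genus $g$. For every Furstenberg measure $\mu$ and every compact Lie group $K$, the action on $\M(K)$ is $\mu$-stiff.
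\end{thm}

There is no restriction on the genus, the rank or the boundary holonomy, and $K$ may be disconnected. Since stationary measures exist on compact spaces, we obtain a statement in which $\mu$ does not appear.

\begin{cor}
Every orbit closure in $\M(K)$ of $\Gamma$, or of the monodromy group of an algebraic family, carries an invariant probability measure.
\end{cor}

There is a continuous version. Let $\QQ\to\T$ be the bundle of unit area quadratic differentials, with at most simple poles at the punctures. Forni and Goldman \cite{FG17} introduced the flat bundle $(\QQ\times\M(K))/\Gamma$, on which $\SL(2,\R)$ acts through the first factor. Let $P\subset\SL(2,\R)$ be the upper triangular group. Eskin and Mirzakhani \cite{EM18} proved that $P$-invariant probability measures on the base $\QQ/\Gamma$ are $\SL(2,\R)$-invariant. Using their theorem on the base, we prove the same on the bundle.

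\begin{thm}\label{thm:P}
For every compact Lie group $K$, every $P$-invariant probability measure on $(\QQ\times\M(K))/\Gamma$ is $\SL(2,\R)$-invariant.
\end{thm}

Once a measure is known to be invariant, Dehn twists become available. When simple closed curves detect all infinitesimal deformations, we obtain theorems of Ratner's type. This includes the setting of \cite{GLX21} for an open dense set of boundary classes.

\begin{thm}\label{thm:equi}
Suppose that either
\begin{enumerate}
\item $K=\SU(2)$, $g\geq1$, and $\CC$ is arbitrary; or
\item $K=\SU(3)$, $\Sigma=\Sigma_{1,1}$, and $1$ is not an eigenvalue of $\CC$.
\end{enumerate}
Then every $\rho\in\Hom_\CC(\pi,K)$ lies in a semialgebraic submanifold $O_\rho$ carrying a probability measure $\nu_\rho$ with smooth positive density, such that the averages \eqref{eq:averages} converge to the image of $\nu_\rho$ for every Furstenberg measure $\mu$ with support $\Gamma$. The orbit closure of $[\rho]$ is the image of $\overline{O_\rho}$. Every ergodic stationary measure is the image of some $\nu_\rho$.

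In case (2) the same holds for a set of finitely supported $\mu$ which is $\ell^1$-dense among the probability measures on $\Gamma$.
\end{thm}

The main tool is a general criterion, proved in a more precise form as Theorem~\ref{thm:entropy}.

\begin{thm}\label{thm:criterion}
Let $\mu$ be a probability measure on a countable group of $C^1$ diffeomorphisms of a closed manifold, such that $\log\sup\|Df^{\pm1}\|$ is integrable. Let $\nu$ be $\mu$-stationary. If
\[
\iint\log\big|\det\big(Df|_{V(x)}\big)\big|\,d\mu(f)\,d\nu(x)\geq0
\]
for every measurable invariant subbundle $V$ of the tangent bundle, then $\nu$ is invariant.
\end{thm}

The invariance principle of Ledrappier, Crauel and Avila--Viana \cite{Le86,Cr90,AV10} reaches this conclusion when \emph{all} Lyapunov exponents are nonnegative. In the presence of negative exponents, invariance is obtained in \cite{BQ11,EM18,BR17} by drift arguments, in the course of classifying the measure. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR25} extend that method to higher dimensional manifolds under further hypotheses. We prove invariance directly, and need no assumption on zero exponents.

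Here is an outline. By averaging over scales, we attach to almost every point the ``dimension of $\nu$ along $V$'' for each subspace $V$ of the tangent space. This function of $V$ is supermodular and equivariant, so its Harder--Narasimhan filtration consists of invariant subbundles. The Furstenberg entropy of $\nu$ is at most a positive combination of the rates at which these subbundles lose volume. On a character variety, symplectic subbundles keep their volume, and Hodge theory prevents isotropic subbundles from losing volume on average. So the entropy vanishes and $\nu$ is invariant.

Several ingredients have antecedents. The relation between entropy, exponents and partial dimensions is modelled on Ledrappier--Young \cite{LY85}, and averaging over scales on Hochman--Shmerkin \cite{HS12}. B\'enard and He \cite{BH24} use submodularity to bound projections in their work on random walks on homogeneous spaces. The positivity for isotropic subspaces is a twisted form of a theorem of Forni \cite{Fo02}, which plays a similar part in \cite{EM18}. The use of twist flows follows \cite{GX11,GLX21}.

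We do not prove stiffness for every finitely supported $\mu$. We classify the invariant measures only under the hypothesis (S) of Section~\ref{sec:twists}.

\section*{Notation and terminology}

The Lie algebra $\fk$ of $K$ carries a fixed invariant inner product. For $a\in K$, write $\fk_a$ for the fixed space of $\Ad(a)$. A representation $\rho$ makes $\fk$ into a $\pi$-module $\fk_{\Ad\rho}$, with space of invariants $\fk^\rho$. Measures on $\M(K)$ are identified with $K$-invariant measures on $\Hom(\pi,K)$. Algebraic sets are real unless stated otherwise. An \emph{algebraic family} has a smooth connected complex quasi-projective base.

Given a basepoint $\sigma_0\in\T$, put $|\gamma|:=d(\sigma_0,\gamma\sigma_0)$. An \emph{isotropic multivector} in a symplectic space is the exterior product of a basis of a nonzero isotropic subspace. The relative entropy of two probability measures is
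\[
\mathsf H(\kappa\,|\,\kappa'):=\int\log\frac{d\kappa}{d\kappa'}\,d\kappa\in[0,\infty].
\]
It vanishes only if $\kappa=\kappa'$. The letter $C$ denotes constants which may change from line to line.

\section{Character varieties and the mapping class group}\label{sec:char}

Choose generators of $\pi$ and an embedding of $K$ in an orthogonal group. Then $R:=\Hom(\pi,K)$ and $R_\CC:=\Hom_\CC(\pi,K)$ are compact algebraic subsets of a Euclidean space $\R^N$, on which $K$ acts isometrically by conjugation. The preimage $\tG\subset\Aut(\pi)$ of $\Gamma$ acts on them by the polynomial maps $\rho\mapsto\rho\circ\phi^{-1}$, which commute with $K$.

For a bijection $f$ of a subset of $\R^N$, let $\ell(f)$ be the least $\ell\geq0$ such that $f$ and $f^{-1}$ are $e^\ell$-Lipschitz for the Euclidean distance.

\begin{lem}\label{lem:lift}
Each $\gamma\in\Gamma$ has a lift $\tilde\gamma\in\tG$ with $\ell(\tilde\gamma)\leq C(1+|\gamma|)$ on $R$.
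\end{lem}

\begin{proof}
Use the hyperbolic metric $\sigma_0$, and put $L=e^{2|\gamma|}$. Let $w$ be a word of length at most two in the generators. If $w$ is trivial or peripheral, then $\gamma$ preserves its conjugacy class. Otherwise the closed geodesic $\gamma(w)$ has length at most $CL$, by Wolpert's inequality. It has as many self-intersections as $w$, so it stays in a compact set independent of $\gamma$. Hence the conjugacy class $\gamma(w)$ has word length at most $CL$.

A finite set of isometries of a Gromov hyperbolic graph moves some vertex by at most a constant plus the largest translation length of its elements and their pairwise products \cite{BF21}. So some lift $\phi$ of $\gamma$ sends the generators to words of length at most $CL$. Choose such a lift $\psi$ of $\gamma^{-1}$. Then $\psi\phi$ is conjugation by an element $u$ which conjugates the generators to words of length at most $CL^2$. As $\pi$ is torsion-free, hyperbolic and not cyclic, $u$ has length at most $CL^2$. Thus $\phi^{-1}$ sends the generators to words of length at most $CL^2$. A word map of length $L'$ is $CL'$-Lipschitz, so we may take $\tilde\gamma=\phi$.
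\end{proof}

Tangent vectors to $R$ at $\rho$ lie in the space of cocycles $Z_\rho:=Z^1(\pi,\fk_{\Ad\rho})$. It has a $\tG$-equivariant filtration
\begin{equation}\label{eq:filtration}
B_\rho\subset\Zpar_\rho\subset Z_\rho ,
\end{equation}
where $B_\rho$ consists of the coboundaries, and $\Zpar_\rho$ of the cocycles which restrict to coboundaries on each boundary circle. The outer pieces
\[
B_\rho\cong\fk/\fk^\rho,\qquad Z_\rho/\Zpar_\rho\subset H^1(\partial\Sigma,\fk_{\Ad\rho})
\]
inherit inner products from $\fk$, which $\tG$ preserves. The middle piece
\[
H_\rho:=\Zpar_\rho/B_\rho
\]
is the image of compactly supported cohomology in $H^1(\Sigma,\fk_{\Ad\rho})$. By Poincar\'e duality, cup product defines an invariant symplectic form $\Omega$ on it \cite{Go84}. All this holds for every $\rho$, reducible or not.

\section{Hodge norms and Furstenberg measures}\label{sec:hodge}

\subsection{The period map}
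For $\sigma\in\T$, the space $H_\rho$ identifies with the space of square-integrable harmonic $1$-forms with values in the flat bundle $\fk_{\Ad\rho}$ \cite{Zu79}. The Hodge star is a complex structure compatible with $\Omega$. The resulting \emph{Hodge norm} $\|v\|_\sigma$ is the least $L^2$ norm of a closed form representing $v$. Hence
\begin{equation}\label{eq:hodge}
\|\gamma v\|_{\gamma\sigma}=\|v\|_\sigma,\qquad
\|v\|_{\sigma'}\leq e^{d(\sigma,\sigma')}\|v\|_\sigma .
\end{equation}
We use the same notation for the induced norms of multivectors.

The subspace $H^{1,0}_\sigma\subset H_\rho\otimes\C$ depends holomorphically on $\sigma$. We recall the classical reason. Fix a complex structure, and let $S$ be the operator on $L^2$ forms of type $(0,1)$ which kills harmonic forms and sends $\bar\partial s$ to $\partial s$. It has norm at most one, because the bundle is unitary. For a Beltrami coefficient $\beta$, the closed forms of type $(1,0)$ in the new structure are $\varphi+\beta\varphi$, where $\varphi=(1-S\beta)^{-1}\varphi_0$ and $\varphi_0$ is holomorphic. These depend holomorphically on $\beta$.

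\begin{lem}\label{lem:isotropic}
Let $\sigma_0\in\T$, let $v_1,\dots,v_j$ be a $\sigma_0$-orthonormal basis of an isotropic subspace of $H_\rho$, and let $w=v_1\wedge\dots\wedge v_j$. There is a positive pluriharmonic function $h$ on $\T$ such that
\[
2\log\|w\|_\sigma\geq h(\sigma_0)-h(\sigma)
\]
for all $\sigma$. Equality holds only if $v_1,\dots,v_j$ are $\sigma$-orthonormal.
\end{lem}

\begin{proof}
Extend the $v_i$ to a $\sigma_0$-orthonormal basis of a Lagrangian subspace, and then to a symplectic basis. By the bilinear relations, the Gram matrix at $\sigma$ of the Lagrangian basis is $Y(\sigma)^{-1}$, where $Y$ is the imaginary part of the holomorphic period matrix. So $Y$ is positive definite and pluriharmonic, and $Y(\sigma_0)=I$.

Let $Y_1$ and $G$ be the upper left $j\times j$ blocks of $Y$ and $Y^{-1}$. Then $G\geq Y_1^{-1}$, so
\[
2\log\|w\|_\sigma=\log\det G\geq-\log\det Y_1\geq j-\Tr\,Y_1 .
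\]
Take $h=\Tr\,Y_1$. Equality forces $Y_1=I$, and then $G=I$.
\end{proof}

\begin{cor}\label{cor:jensen}
If $\mu$ is a Furstenberg measure with basepoint $\sigma_0$ and $w$ is an isotropic multivector of $H_\rho$, then
\begin{equation}\label{eq:jensen}
\sum_\gamma\mu(\gamma)\log\|\gamma w\|_{\sigma_0}\geq\log\|w\|_{\sigma_0}.
\end{equation}
If equality holds, then some nonzero $v\in H_\rho$ satisfies $\|\gamma v\|_{\sigma_0}=\|v\|_{\sigma_0}$ for all $\gamma$ in the support of $\mu$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:isotropic} at the points $\gamma^{-1}\sigma_0$ and use Definition~\ref{def:F}.
\end{proof}

\subsection{Existence}
The next construction is a variant of the discretization of Furstenberg \cite{Fu71} and Lyons--Sullivan \cite{LS84}.

\begin{prop}\label{prop:exist}
The monodromy group of an algebraic family is the support of a Furstenberg measure. In particular, so is $\Gamma$.
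\end{prop}

\begin{proof}
The group $\Gamma$ is the monodromy group of the universal family of pluricanonically embedded pointed curves, so it suffices to prove the first statement. By the Lefschetz theorem for quasi-projective varieties, we may restrict the family to a curve without changing its monodromy group. After removing points, the base is a hyperbolic surface $\Delta\backslash\mathbb H$ of finite area. The classifying map $F:\mathbb H\to\T$ is equivariant and holomorphic, hence Lipschitz by the Schwarz lemma.

Choose a disc $D\subset\mathbb H$, with centre $o$ and radius $r$, whose $\Delta$-translates are disjoint. Let $(z_i)$ be the Markov chain which starts at a uniform point of $D$ and jumps from $z$ to a uniform point within distance $2r$ of $z$. For some $\epsilon>0$, the law of a jump from any point of $\lambda D$ dominates $2\epsilon$ times the uniform law on $\lambda D$. So we may generate such a jump by tossing a coin which shows heads with probability $\epsilon$. On heads the chain lands uniformly in $\lambda D$, and on tails it uses the remaining part of the law.

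Stop just after the first heads, at time $\tau$ and in the disc $\lambda D$. The chain projects to a chain on $\Delta\backslash\mathbb H$ preserving the finite area measure, so $\E\tau<\infty$ by Kac's lemma. Hence the distance from $o$ to $\lambda o$ has finite mean. Every $\lambda\in\Delta$ occurs with positive probability.

If $h$ is positive and pluriharmonic on $\T$, then $h(F(z_i))$ is a positive martingale. Given $\lambda$, the point $z_\tau$ is uniform in $\lambda D$. Therefore
\[
\E\,h(F(\lambda o))=\E\,h(F(z_\tau))\leq h(F(o)).
\]
Take $\sigma_0=F(o)$, and let $\mu$ be the law of the monodromy of $\lambda^{-1}$.
\end{proof}

\section{Entropy and invariant subbundles}\label{sec:entropy}

This section is independent of character varieties. Let $Y\subset\R^N$ be a bounded embedded submanifold of dimension $k$. Let $(A,\mu)$ be a standard probability space and $\BB$ a standard Borel space. (The space $\BB$ is a point except in the proof of Theorem~\ref{thm:P}.) Suppose that each $a\in A$ acts on $X=\BB\times Y$ by
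\[
a(b,y)=\big(ab,\,f_{a,b}(y)\big).
\]
Here $ab$ and $f_{a,b}$ depend measurably on $(a,b)$, and $f_{a,b}$ lies in a countable set of $C^1$ diffeomorphisms of $Y$.

Let $\nu$ be a stationary probability measure on $X$, with marginal $m$ on $\BB$ and conditional measures $\nu_b$ on $Y$. Assume that $\ell(f_{a,b})$ is $\mu\otimes m$-integrable. For $x=(b,y)$ write $T_x=T_yY$. A measurable family of subspaces $V(x)\subset T_x$, whose dimension may vary, is an \emph{invariant subbundle} if $Df_{a,b}V(x)=V(ax)$ almost everywhere. Put
\[
\Lambda(V):=\iint\log\big|\det\big(Df_{a,b}|_{V(x)}\big)\big|\,d\mu\,d\nu,
\qquad
\mathsf h:=\iint\mathsf H\big((f_{a,b})_*\nu_b\,\big|\,\nu_{ab}\big)\,d\mu\,dm .
\]

\begin{thm}\label{thm:entropy}
There are invariant subbundles $V_s$, for $0<s\leq N$, such that
\[
\mathsf h\leq-\int_0^N\Lambda(V_s)\,ds .
\]
In particular, if $\Lambda(V)\geq0$ for every invariant subbundle $V$, then $(f_{a,b})_*\nu_b=\nu_{ab}$ almost everywhere.
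\end{thm}

Theorem~\ref{thm:criterion} follows by embedding the manifold in some $\R^N$.

\subsection{Averaging over scales}
For a probability measure $\kappa$ on $\R^N$ and radii $r\leq r'$,
\[
\int\frac{\kappa(\Ball(y,r'))}{\kappa(\Ball(y,r))}\,d\kappa(y)\leq C(r'/r)^N ,
\]
as one sees by summing over a grid of cubes of diameter $r$. Define
\[
I_t(x):=-\log\nu_b\big(\Ball(y,e^{-t})\big).
\]
This is nonnegative and nondecreasing in $t$. For $t\geq0$ we get
\[
\int e^{I_t}\,d\nu_b\leq Ce^{Nt},\qquad\int e^{I_{t+1}-I_t}\,d\nu_b\leq C .
\]
Apply Markov's inequality at integer times. It shows that $J(x):=\sup_{t\geq1}I_t(x)/t$ satisfies $\int J\,d\nu_b\leq C$ for all $b$. With the Borel--Cantelli lemma, it also shows that almost everywhere
\begin{equation}\label{eq:growth}
\limsup_{t\to\infty}I_t(x)/t\leq N,\qquad I_{t+1}(x)-I_t(x)=o(t).
\end{equation}

A \emph{body} is a compact convex symmetric neighbourhood of $0$ in $T_x$. Let $\dist(Q,Q')$ be the least $r$ with $e^{-r}Q\subset Q'\subset e^rQ$, and let $Q_x$ be the Euclidean unit ball. A decreasing family of neighbourhoods $E_t\subset Y$ of $y$ has \emph{shape} $Q$ if, in a chart,
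\[
y+e^{-t-\epsilon}Q\subset E_t\subset y+e^{-t+\epsilon}Q
\]
for each $\epsilon>0$ and all large $t$. This does not depend on the chart. Euclidean balls have shape $Q_x$, and a $C^1$ diffeomorphism transforms shapes by its derivative. If $E_t,E'_t$ have shapes $Q,Q'$, then each family lies between two time shifts of the other. By \eqref{eq:growth},
\begin{equation}\label{eq:shift}
\limsup_{T\to\infty}\frac1T\int_0^T\big|\log\nu_b(E_t)-\log\nu_b(E'_t)\big|\,dt\leq N\dist(Q,Q').
\end{equation}

Given finitely supported probability measures $p_j$ on the integers $T\geq j$, write
\[
\Av_jF:=\sum_Tp_j(T)\,\frac1T\int_0^TF(t)\,dt,\qquad\Av F:=\lim_{j\to\infty}\Av_jF .
\]

\begin{lem}\label{lem:mean}
The $p_j$ can be chosen so that, for almost every $x$ and every body $Q\subset T_x$, the limit
\[
\Phi_x(Q):=\Av\big(-\log\nu_b(E_t)-I_t(x)\big)
\]
exists and is the same for all families $E_t$ of shape $Q$. The function $\Phi_x$ is nonincreasing and $N$-Lipschitz, and $\Phi_x(Q_x)=0$. There is $\delta(x)\in[0,N]$ such that, for all $Q$ and $u\in\R$,
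\begin{equation}\label{eq:homog}
\Phi_x(e^{-u}Q)=\Phi_x(Q)+\delta(x)u .
\end{equation}
\end{lem}

\begin{proof}
Partition $Y$ into countably many Borel pieces, each lying in a chart. Choose a dense sequence of bodies $Q^i\subset\R^k$. Let $F^i_T(x)$ be the average over $[0,T]$ of the function in the statement, where $E_t$ is the part of $y+e^{-t}Q^i$ in the chart. By \eqref{eq:shift}, $S^i(x):=\sup_{T\geq1}|F^i_T(x)|$ is finite almost everywhere. The vectors
\[
\big(2^{-i}F^i_T/(1+S^i)\big)_{i\geq1}
\]
are bounded in the Hilbert space $L^2(\nu;\ell^2)$. By weak compactness and Mazur's lemma, suitable convex combinations with $T\to\infty$ converge in norm, and a subsequence converges almost everywhere. This defines the $p_j$.

By \eqref{eq:shift}, convergence extends to all bodies and all families, and $\Phi_x$ is $N$-Lipschitz. Monotonicity is clear. Finally, by \eqref{eq:growth}, replacing $E_t$ by $E_{t+u}$ changes the average over $[0,T]$ by $uI_T(x)/T+o(1)$. This gives \eqref{eq:homog}.
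\end{proof}

\subsection{Submodularity}
Given a basis of $T_x$ and $p\in\R^k$, let $Q(p)$ be the box $\{v:|v_i|\leq e^{-p_i}\}$. Write $p\vee q$ and $p\wedge q$ for the coordinatewise maximum and minimum.

\begin{lem}\label{lem:submod}
There is a constant $C$ such that for almost every $x$, every basis of $T_x$ and all $p,q$,
\[
\Phi_x(Q(p\vee q))+\Phi_x(Q(p\wedge q))\leq\Phi_x(Q(p))+\Phi_x(Q(q))+C .
\]
\end{lem}

\begin{proof}
Since $\Phi_x$ is Lipschitz, it suffices to treat countably many cases: a chart, a rational basis in it, and $p,q\in(\log2)\Z^k$. Let $\kappa$ be the measure $\nu_b$ in the chart, and put
\[
r_t(y):=\frac{\kappa\big(y+e^{-t}Q(p)\big)\;\kappa\big(y+e^{-t}Q(q)\big)}
{\kappa\big(y+e^{-t}Q(p\vee q)\big)\;\kappa\big(y+2e^{-t}Q(p\wedge q)\big)} .
\]
We must bound $\Av\log r_t$ from above.

Fix $t$, and rescale the coordinates so that $e^{-t}Q(p\vee q)=[-1,1]^k$. Split $\R^k=\R^{k_1}\times\R^{k_2}$ according to whether $p_i<q_i$. The boxes in the numerator become $Q_1\times[-1,1]^{k_2}$ and $[-1,1]^{k_1}\times Q_2$, and $e^{-t}Q(p\wedge q)$ becomes $Q_1\times Q_2$. Tile $\R^k$ by translates $S$ of $\frac12(Q_1\times Q_2)$, and tile each $S$ by unit cubes $z_1\times z_2$. Put
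\[
S^*=S+Q_1\times Q_2,\qquad z_i^*=z_i+[-1,1]^{k_i}.
\]
For $y\in z_1\times z_2\subset S$ we have
\[
r_t(y)\leq\frac{\kappa\big(S^*\cap(\R^{k_1}\times z_2^*)\big)\;\kappa\big(S^*\cap(z_1^*\times\R^{k_2})\big)}
{\kappa(z_1\times z_2)\;\kappa(S^*)} .
\]
Integrate over $z_1\times z_2$, and sum over $z_1$ and $z_2$. The sets $z_i^*$ have bounded overlap, so $\int_Sr_t\,d\kappa\leq C\kappa(S^*)$.

The sets $S^*$ also have bounded overlap, and in the original coordinates their diameters tend to zero as $t\to\infty$. So for every compact $F$, the integral $\int_Fr_t\,d\kappa$ is bounded in $t$, with upper limit at most $C\kappa(F)$. Here $C$ depends only on $k$. By Fatou's lemma, $\liminf_j\Av_jr_t\leq C$ almost everywhere. Since $\log r_t\leq r_t$, the lemma follows.
\end{proof}

\subsection{Entropy}
Abbreviate $f=f_{a,b}$, and define
\[
c(a,x):=\Phi_x\big(Df^{-1}Q_{ax}\big).
\]
This is integrable, since $|c|\leq N\ell(f)$.

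\begin{lem}\label{lem:cocycle}
We have $\mathsf h\leq-\iint c\,d\mu\,d\nu$. For almost every $(a,x)$ and every body $Q\subset T_x$,
\begin{equation}\label{eq:equivariant}
\Phi_{ax}(Df\,Q)=\Phi_x(Q)-c(a,x).
\end{equation}
\end{lem}

\begin{proof}
Let $\Ball_t=\Ball(f(y),e^{-t})$ and $\theta_t=f_*\nu_b(\Ball_t)/\nu_{ab}(\Ball_t)$. Then
\begin{equation}\label{eq:coboundary}
I_t(ax)-I_t(x)=\big(-\log\nu_b(f^{-1}\Ball_t)-I_t(x)\big)+\log\theta_t .
\end{equation}
By stationarity, the left side has integral zero with respect to $\mu\otimes\nu$.

The family $f^{-1}\Ball_t$ has shape $Df^{-1}Q_{ax}$, so the averages $\Av_j$ of the first term on the right converge to $c(a,x)$. This term is at least $I_{t-\ell(f)}(x)-I_t(x)$. Hence its averages are bounded below by the integrable function $-\ell(f)J(x)$.

For the second term, apply Besicovitch's differentiation theorem and maximal inequality with respect to $f_*\nu_b$. They show that $\theta_t$ converges almost everywhere to some $\theta\in(0,\infty]$, and that
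\[
\nu_b\big\{\sup\nolimits_t\theta_t^{-1}>\lambda\big\}\leq C/\lambda .
\]
So $\inf_t\log\theta_t$ also has an integrable lower bound.

Apply $\Av_j$ to \eqref{eq:coboundary}, integrate, and use Fatou's lemma:
\[
\iint(c+\log\theta)\,d\mu\,d\nu\leq0 .
\]
In particular $\theta$ is finite almost everywhere. So $f_*\nu_b$ is absolutely continuous with respect to $\nu_{ab}$, and $\theta$ is its density at $f(y)$. Thus $\iint\log\theta=\mathsf h$, which proves the first claim.

The differentiation theorem holds for the balls of any norm on $\R^k$. So for $Q'$ in a countable dense set of bodies, and $E_t=f(y)+e^{-t}Q'$ in a chart, the ratio $f_*\nu_b(E_t)/\nu_{ab}(E_t)$ also tends to $\theta$ almost everywhere. Therefore
\[
\log\frac{\nu_{ab}(\Ball_t)}{\nu_{ab}(E_t)}=\log\frac{\nu_b(f^{-1}\Ball_t)}{\nu_b(f^{-1}E_t)}+o(1).
\]
Applying $\Av$ gives \eqref{eq:equivariant} for $Q=Df^{-1}Q'$, and continuity gives it for all $Q$.
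\end{proof}

\subsection{The filtration}
For a subspace $V\subset T_x$ and $u\geq0$, let
\[
g_V(u):=\Phi_x\big(Q_x\cap(V+e^{-u}Q_x)\big).
\]
In an orthonormal basis adapted to $V$, this body is at bounded distance from the box with exponents $0$ along $V$ and $u$ across $V$. Denote these exponents by $(0,u)$. Lemma~\ref{lem:submod} with $p=(0,u+u')$ and $q=(u,u)$, together with \eqref{eq:homog}, gives
\[
g_V(u)+g_V(u')\leq g_V(u+u')+C .
\]
By Fekete's lemma, we may define the \emph{dimension along $V$}:
\[
e_x(V):=\delta(x)-\lim_{u\to\infty}\frac{g_V(u)}u=\delta(x)-\sup_{u>0}\frac{g_V(u)-C}u .
\]
It is nondecreasing and upper semicontinuous in $V$, with $e_x(0)=0$ and $e_x(T_x)=\delta(x)$.

The limit is unchanged if the bodies are moved a bounded distance. This has two consequences. First, \eqref{eq:equivariant} gives $\delta(ax)=\delta(x)$ and
\begin{equation}\label{eq:einv}
e_{ax}(Df\,V)=e_x(V).
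\end{equation}
Second, we may apply Lemma~\ref{lem:submod} in a basis adapted to two given subspaces, and obtain
\begin{equation}\label{eq:supermod}
e_x(V\cap V')+e_x(V+V')\geq e_x(V)+e_x(V').
\end{equation}

For $s>0$ the function $V\mapsto e_x(V)-s\dim V$ attains its maximum, and by \eqref{eq:supermod} the sum of two maximizers is a maximizer. Let $V_s(x)$ be the largest one. It is measurable in $(s,x)$, and $V_s$ is an invariant subbundle by \eqref{eq:einv}.

\begin{lem}\label{lem:HN}
For every subspace $U\subset T_x$,
\[
e_x(U)\leq\int_0^N\dim\big(U\cap V_s(x)\big)\,ds ,
\]
with equality for $U=T_x$.
\end{lem}

\begin{proof}
Let $M(s)$ be the maximum of $e_x(V)-s\dim V$ over $V\subset U$. It is convex and piecewise linear, with $M(0)=e_x(U)$ and $M(N)=0$. Where it is differentiable, $-M'(s)=\dim V$ for any $V\subset U$ attaining the maximum. Such a $V$ does at least as well as $V\cap V_s$. By \eqref{eq:supermod}, $V+V_s$ then does at least as well as $V_s$, so $V\subset V_s$. Hence $-M'(s)\leq\dim(U\cap V_s)$, with equality if $U=T_x$. Now integrate.
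\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $x_0=x$ have law $\nu$, let $a_1,a_2,\dots$ be independent with law $\mu$, and put $x_j=a_jx_{j-1}$. Let $L_j:T_{x}\to T_{x_j}$ be the derivative of the composition. By \eqref{eq:equivariant},
\begin{equation}\label{eq:birkhoff}
\sum_{i=1}^jc(a_i,x_{i-1})=\Phi_x\big(L_j^{-1}Q_{x_j}\big).
\end{equation}

Oseledets' theorem gives, almost surely, exponents $\lambda_1<\dots<\lambda_r$ and a flag $0=U_0\subset\dots\subset U_r=T_x$, such that vectors in $U_i\setminus U_{i-1}$ grow at rate $\lambda_i$. Choose an orthonormal basis adapted to the flag, and let $p\in\R^k$ list the growth rates of its vectors. The determinant of $L_j$ grows at rate $\sum p_i$, so
\begin{equation}\label{eq:oseledets}
\dist\big(L_j^{-1}Q_{x_j},\,Q(jp)\big)=o(j).
\end{equation}

Let $p^i$ be the vector $p$ with its entries truncated above at $\lambda_i$. Apply Lemma~\ref{lem:submod} to $jp^{i+1}$ and the constant vector $j\lambda_i$. With \eqref{eq:homog}, this gives
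\[
\Phi_x(Q(jp^{i+1}))\geq\Phi_x(Q(jp^i))+g_{U_i}\big(j(\lambda_{i+1}-\lambda_i)\big)-C .
\]
Also $\Phi_x(Q(jp^1))=j\lambda_1\delta(x)+O(1)$. Sum over $i$, and use \eqref{eq:oseledets} and Lemma~\ref{lem:HN}:
\begin{align*}
\liminf_{j\to\infty}\frac1j\Phi_x\big(L_j^{-1}Q_{x_j}\big)
&\geq\lambda_r\,e_x(T_x)-\sum_{i=1}^{r-1}(\lambda_{i+1}-\lambda_i)\,e_x(U_i)\\
&\geq\int_0^N\sum_{i=1}^r\lambda_i\,\dim\frac{U_i\cap V_s(x)}{U_{i-1}\cap V_s(x)}\;ds .
\end{align*}
By \eqref{eq:oseledets}, the integrand is the growth rate of $\det(L_j|_{V_s(x)})$. Its expectation is $\Lambda(V_s)$, by Birkhoff's theorem. By \eqref{eq:birkhoff} and Birkhoff's theorem, the left side has expectation $\iint c\,d\mu\,d\nu$. This is at most $-\mathsf h$, by Lemma~\ref{lem:cocycle}.
\end{proof}

\section{Stiffness}\label{sec:stiff}

Keep $(A,\mu)$ and $\BB$ as in Section~\ref{sec:entropy}. Let $\gamma:A\times\BB\to\Gamma$ and $\sigma:\BB\to\T$ be measurable, and let $a$ act on $\BB\times\M(K)$ by
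\[
a(b,[\rho])=\big(ab,\,\gamma(a,b)[\rho]\big).
\]

\begin{prop}\label{prop:stiff}
Let $\nu$ be an ergodic stationary probability measure on $\BB\times\M(K)$, for which $|\gamma(a,b)|$ and $d(\sigma_0,\sigma(b))$ are integrable. Suppose that for almost every $(b,[\rho])$ and every isotropic multivector $w$ of $H_\rho$,
\begin{equation}\label{eq:noloss}
\int\log\|\gamma(a,b)w\|_{\sigma(ab)}\,d\mu(a)\geq\log\|w\|_{\sigma(b)} .
\end{equation}
Then $\gamma(a,b)_*\nu_b=\nu_{ab}$ almost everywhere.
\end{prop}

\begin{proof}
Lift the $\nu_b$ to $K$-invariant measures on $R$, and let $f_{a,b}$ be the lift of $\gamma(a,b)$ given by Lemma~\ref{lem:lift}. The lifted measure is stationary, because $f_{a,b}$ commutes with $K$. Taking successive singular loci \cite[\S3.3]{BCR98} partitions $R$ into finitely many embedded submanifolds, each invariant under $\tG\times K$. By ergodicity, one of them, say $Y$, has full measure. By Theorem~\ref{thm:entropy}, it suffices to show that $\Lambda(V)\geq0$ for each invariant subbundle $V$ of $TY$.

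Let $x=(b,\rho)$. Let $W\subset H_\rho$ be the image of $V(x)\cap\Zpar_\rho$, and let $W_0$ be the kernel of $\Omega|_W$. By \eqref{eq:filtration}, $V(x)$ has an equivariant filtration with successive quotients
\[
V(x)\cap B_\rho,\qquad W_0,\qquad W/W_0,\qquad V(x)/(V(x)\cap\Zpar_\rho).
\]
The first and last carry invariant inner products, and the third carries an invariant symplectic form. Give $W_0$ the Hodge norm of $\sigma(b)$. Together these define a measurable volume element on $V(x)$, for which the logarithm of the Jacobian is
\[
\log\|\gamma(a,b)w\|_{\sigma(ab)}-\log\|w\|_{\sigma(b)} .
\]
Here $w$ spans the top exterior power of $W_0$, and the expression is zero if $W_0=0$. It is integrable by \eqref{eq:hodge}. Its integral is nonnegative by \eqref{eq:noloss}, since $W_0$ is isotropic.

The integrand of $\Lambda(V)$ differs from this function by $u(ax)-u(x)$ for some measurable $u$. The difference is integrable. Its integral is zero, by stationarity and dominated convergence applied to truncations of $u$. Hence $\Lambda(V)\geq0$.
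\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
Existence is Proposition~\ref{prop:exist}. For stiffness, it suffices to treat ergodic stationary measures. Apply Proposition~\ref{prop:stiff} with $A=\Gamma$, $\BB$ a point and $\sigma=\sigma_0$. Condition \eqref{eq:noloss} is Corollary~\ref{cor:jensen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
Let $\mu$ be a compactly supported, absolutely continuous, $\SO(2)$-bi-invariant probability measure on $A=\SL(2,\R)$. If $\nu'$ is $P$-invariant, then its $\SO(2)$-average is $\mu$-stationary. For a test function $\varphi$, the translates of this average give the Poisson integral of the function $aP\mapsto a_*\nu'(\varphi)$ on the circle $A/P$. If the average is invariant, this function is therefore constant, and $\nu'$ is invariant. So it suffices to show that each ergodic $\mu$-stationary measure $\nu$ is invariant. By lifting measures to a finite cover, we may replace $\Gamma$ by a torsion-free normal subgroup $\Gamma_0$ of finite index.

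Let $\BB=\QQ/\Gamma_0$. The marginal $m$ of $\nu$ is stationary and ergodic. By \cite{EM18}, applied to orientation double covers, it is $\SL(2,\R)$-invariant. Choose a measurable section $q:\BB\to\QQ$ whose footpoint $\sigma(b)\in\T$ is as close as possible to $\sigma_0$. Define $\gamma(a,b)\in\Gamma_0$ by
\[
q(ab)=\gamma(a,b)\,a\,q(b).
\]
This identifies the flat bundle with $\BB\times\M(K)$, with the action above.

Let $\varepsilon(b)$ be the length of the shortest saddle connection. Every essential curve has extremal length at least $\varepsilon(b)^2$, so
\[
d(\sigma_0,\sigma(b))\leq C\big(1+|\log\varepsilon(b)|\big)
\]
by \cite{Mi96}. Moreover $m\{\varepsilon<r\}=O(r^2)$ \cite{Ve98,EM01}. Hence $d(\sigma_0,\sigma(b))$ is integrable. So is $|\gamma(a,b)|$, which is at most $d(\sigma_0,\sigma(b))+d(\sigma_0,\sigma(ab))+C$.

Finally, $\gamma(a,b)^{-1}\sigma(ab)$ is the footpoint of $aq(b)$. Its law is rotation invariant on the Teichm\"uller disc of $q(b)$, whose centre is $\sigma(b)$. So \eqref{eq:noloss} follows from Lemma~\ref{lem:isotropic} and the mean value property. By Proposition~\ref{prop:stiff} and the invariance of $m$, almost every $a$ preserves $\nu$. The stabilizer of $\nu$ has positive Haar measure, so it is all of $\SL(2,\R)$.
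\end{proof}

\section{The Dehn twists}\label{sec:twists}

From now on $K$ is connected. Let $\alpha$ be a simple closed curve, and $a=\rho(\alpha)$. A class $v\in H_\rho$ has a restriction
\[
v|_\alpha\in H^1(\alpha,\fk_{\Ad\rho})\cong\fk_a .
\]
In this section and in Section~\ref{sec:equi} we assume:
\begin{itemize}
\item[(S)] For every $\rho\in R_\CC$, no nonzero $v\in H_\rho$ restricts to zero on all simple closed curves.
\end{itemize}

For $z\in K$ commuting with $a$, let $\rho_z$ be obtained by cutting the flat bundle along $\alpha$ and regluing by $z$. A suitable lift of the Dehn twist $\tau_\alpha$ acts by $\rho\mapsto\rho_a$. For $\zeta\in\fk_a$, the velocity $\xi_\alpha(\zeta)$ of the \emph{twist flow} $t\mapsto\rho_{\exp t\zeta}$ satisfies \cite{Go86}
\begin{equation}\label{eq:duality}
\Omega\big(\xi_\alpha(\zeta),v\big)=\pm\langle\zeta,v|_\alpha\rangle\qquad(v\in H_\rho).
\end{equation}

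\subsection{Expansion}
Call a probability measure $\mu$ on $\Gamma$ \emph{expanding} if it has finite first moment, its support generates $\Gamma$, and \eqref{eq:jensen} holds strictly for all $\rho\in R_\CC$ and all isotropic multivectors.

\begin{prop}\label{prop:expanding}
Every Furstenberg measure with support $\Gamma$ is expanding. If $\fk^\rho=0$ for all $\rho\in R_\CC$, then the finitely supported expanding measures are $\ell^1$-dense.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:jensen}, it suffices for the first claim to show that the Hodge norms of each nonzero $v\in H_\rho$ are unbounded on $\Gamma\sigma_0$. Choose $\alpha$ with $\zeta:=v|_\alpha\neq0$. Take an annulus $\R/\Z\times[0,1]$ around $\alpha$ on which $\tau_\alpha(\theta,r)=(\theta+\chi(r),r)$, and regard $\zeta$ as a parallel section on it. Represent $v$ by a compactly supported closed form $\eta$ equal to $\zeta\,d\theta$ on the annulus. Let $v_j$ be the class of $\eta-j\zeta\,d\chi$.

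The pullback of this form by $\tau_\alpha^j$ has the same pointwise norm as $\eta$. So $\|v_j\|_{\tau_\alpha^j\sigma_0}$ is bounded. But $|\Omega(v,v_j)|=j|\zeta|^2$, so $\|v\|_{\tau_\alpha^j\sigma_0}\to\infty$.

If $\fk^\rho=0$ throughout, then the $H_\rho$ form a vector bundle with continuous Hodge norms over the compact manifold $R_\CC$. So the two sides of \eqref{eq:jensen} differ by at least some $2\epsilon>0$. By \eqref{eq:hodge} and the moment condition, the normalized restriction $\mu_1$ of $\mu$ to a large finite set still gains $\epsilon$. Then $\mu_1^{*j}$ gains $j\epsilon$. Given any finitely supported $\mu'$ and $0<t<1$, the measure $(1-t)\mu'+t\mu_1^{*j}$ is therefore expanding for large $j$.
\end{proof}

\subsection{Invariant subvarieties}
Below, \emph{invariant} means invariant under $\tG\times K$. Call a finite measure on an algebraic set $Z$ \emph{diffuse} if it vanishes on all algebraic subsets of smaller dimension.

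\begin{prop}\label{prop:twists}
Let $Z\subset R_\CC$ be an invariant algebraic set whose irreducible components have the same dimension. There is a smooth invariant Zariski open subset $Z'\subset Z$, with complement of smaller dimension, such that:
\begin{enumerate}
\item $T_\rho Z/B_\rho$ is a symplectic subspace of $H_\rho$ for all $\rho\in Z'$;
\item on each connected component of $Z'$, all diffuse invariant measures are multiples of a single smooth positive density.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to find a nonempty Zariski open set with these properties in each irreducible component $Z_1$, and then take the union of all translates. A power of each Dehn twist preserves $Z_1$.

Apply (S) at a point of $Z_1$ where $\fk^\rho$, $\Zpar_\rho$ and all the $\fk_{\rho(\alpha)}$ have their generic dimensions. We find finitely many simple closed curves whose restrictions detect $H_\rho$ there. They do so on a nonempty Zariski open set of smooth points of $Z$, on which we may assume that $\dim\fk_{\rho(\alpha)}$ is constant for these curves. Let $U$ be a small connected neighbourhood of a point $\rho_0$ of this set.

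Fix one of the curves $\alpha$, and put $a_0=\rho_0(\alpha)$. By the slice theorem, each $a$ near $a_0$ can be written
\[
a=k\,a_0e^{u}\,k^{-1},\qquad k\in K,\quad u\in\fk_{a_0},
\]
with $k$ and $u$ analytic in $a$. For $a=\rho(\alpha)$ and $\rho\in U$, the element $u$ is central in $\fk_{a_0}$, because $\dim\fk_a$ is constant. So these elements $a_0e^u$ topologically generate a compact abelian group $S$. Its Lie algebra $\fs$ contains all these $u$. Differentiating,
\begin{equation}\label{eq:restriction}
v|_\alpha\in\Ad(k)\fs\qquad\text{for all }\rho\in U,\ v\in T_\rho Z .
\end{equation}

The dimension of $\overline{\langle\rho(\alpha)\rangle}$ is the rank of the multiplicative group generated by the eigenvalues of $\rho(\alpha)$. It therefore takes its maximum on $Z_1$ outside a countable union of proper algebraic subsets. Call $\rho$ \emph{generic} if the maximum is attained at $\rho$. Each nontrivial character of $S$ takes the value $1$ at $a_0e^u$ only on a proper analytic subset of $U$, so the maximum equals $\dim S$. Thus for generic $\rho\in U$, the group $\overline{\langle\rho(\alpha)\rangle}$ has Lie algebra $\Ad(k)\fs$.

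For $\zeta\in\fs$, consider the analytic vector field $\xi_\alpha(\Ad(k)\zeta)$ along $U$. At a generic $\rho$, its trajectory lies in the closure of the orbit of $\rho$ under any given power of $\tau_\alpha$. So the field is tangent to $Z$ at generic points, and hence on all of $U$.

Let $\nu$ be a diffuse invariant measure, and disintegrate it over $a=\rho(\alpha)$. The conditional measures are invariant under $\rho\mapsto\rho_a$, hence under $\rho\mapsto\rho_z$ for all $z\in\overline{\langle a\rangle}$. Almost every point is generic. So the Lie derivative of $\nu|_U$ along our vector field vanishes in the sense of distributions.

Now let $\alpha$ and $\zeta$ vary. At any $\rho\in U$, let $\Xi$ be the subspace of $W:=T_\rho Z/B_\rho$ spanned by these fields. If $v\in W$ is $\Omega$-orthogonal to $\Xi$, then \eqref{eq:duality} and \eqref{eq:restriction} give $v|_\alpha=0$ for each of our curves, so $v=0$. Hence $W$ injects into $\Xi^*$. This forces $\Xi=W$, and proves (1).

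Together with the fields of the $K$-action, the twist fields thus span $TU$, and they all annihilate $\nu$. In coordinates this says $\partial_i\nu=b_i\nu$, for smooth functions $b_i$ which do not depend on $\nu$. A distribution solving this system is smooth and is determined by its value at one point. This proves (2).
\end{proof}

\section{The cases of \texorpdfstring{$K=\SU(2)$ and $K=\SU(3)$}{K=SU(2) and K=SU(3)}}\label{sec:cases}

\begin{prop}\label{prop:cases}
Condition \textup{(S)} holds in both cases of Theorem~\ref{thm:equi}. In the second case $\fk^\rho=0$ for all $\rho\in R_\CC$.
\end{prop}

\begin{proof}
Suppose that $v\in H_\rho$ restricts to zero on all simple closed curves. Then the differentials of their trace functions vanish on $v$. These traces generate the ring of complex characters in both cases: see \cite{GX11} for $\SL(2,\C)$, and \cite{La07} or \cite[\S4]{GLX21} for $\SL(3,\C)$ on $\Sigma_{1,1}$. At an irreducible representation, the differentials of characters separate the points of $H^1$. So $v=0$ if $\rho$ is irreducible.

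A reducible representation in $\SU(3)$ has an invariant line, on which every commutator acts trivially. The boundary of $\Sigma_{1,1}$ is a commutator. So in the second case all representations are irreducible, and we are done.

It remains to treat abelian representations in $\SU(2)$. Then $\fk_{\Ad\rho}$ is a sum of trivial modules and at most one module $\C_\chi$, with $\chi$ a nontrivial character. Since $g\geq1$, nonseparating simple loops generate $\pi$. This disposes of the trivial modules, and provides such a loop $\alpha$ with $\chi(\alpha)\neq1$.

Represent the $\C_\chi$-component of $v$ by a cocycle $u$ with $u(\alpha)=0$. If a simple loop $\beta$ crosses $\alpha$ once, at the basepoint, then $[\alpha,\beta]$ is freely homotopic to a simple closed curve on which $\chi$ is trivial. Hence
\[
0=u([\alpha,\beta])=(\chi(\alpha)-1)\,u(\beta).
\]
Such loops $\beta$ generate $\pi$ together with $\alpha$, so $u=0$.
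\end{proof}

\section{Equidistribution}\label{sec:equi}

By Propositions~\ref{prop:expanding} and~\ref{prop:cases}, Theorem~\ref{thm:equi} is a special case of the following.

\begin{thm}
Let $K$ be connected, assume \textup{(S)}, and let $\rho\in R_\CC$. There are an invariant semialgebraic submanifold $O_\rho$ containing $\rho$, and an invariant probability measure $\nu_\rho$ on it with smooth positive density, such that the averages \eqref{eq:averages} converge to $\nu_\rho$ for every expanding $\mu$. The orbit closure of $[\rho]$ is the image of $\overline{O_\rho}$, and every ergodic $\mu$-stationary measure on $\M_\CC(K)$ is one of the $\nu_\rho$.
\end{thm}

\begin{proof}
Let $Z$ be the Zariski closure of the orbit of $\rho$ under $\tG\times K$. Its irreducible components are permuted transitively. Let $\nu_T$ denote the averages \eqref{eq:averages}, and let $\nu$ be a limit point. By Proposition~\ref{prop:stiff}, applied to its ergodic components, $\nu$ is invariant. We first show that $\nu$ is diffuse on $Z$, by a drift argument in the spirit of \cite{EMa04}.

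Suppose not. Take an irreducible algebraic set of least dimension with positive mass. Its translates have equal masses and null intersections, so they are finite in number. Their union $Y$ is invariant and $\dim Y<\dim Z$. Hence $Y$ misses the orbit of $\rho$. By minimality, $\nu|_Y$ is carried by the set $Y'$ of Proposition~\ref{prop:twists}.

\medskip\noindent\emph{Step 1: the normal bundle of $Y$ is expanded.}
For $y\in Y'$, the space $\Zpar_y/T_yY$ has a Euclidean quotient norm $|\cdot|$. By Proposition~\ref{prop:twists}(1), it identifies equivariantly with the symplectic complement of $T_yY/B_y$ in $H_y$, so it also has a Hodge norm $\|\cdot\|_{\sigma_0}$. Let $C(y)$ bound the absolute value of the logarithm of their ratio.

Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$. Put
\[
\phi_j=\tilde\gamma_j\cdots\tilde\gamma_1,\qquad
L_j=\sum_{i\leq j}\big(1+\ell(\tilde\gamma_i)+|\gamma_i|\big),\qquad
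b_j(y)=\min_{|v|=1}\E\log|D\phi_jv| .
\]
If the normal space is zero, put $b_j(y)=\E L_j$. Since $\mu$ is expanding, there is a measurable function $0<\epsilon(y)\leq1$ such that every nonzero vector of $H_y$ gains at least $\epsilon(y)$ in \eqref{eq:jensen}. Comparing the two norms gives
\[
b_j(y)\geq\sum_{i=0}^{j-1}\E\,\epsilon(\phi_iy)-\E\min\big(C(y)+C(\phi_jy),\,L_j\big).
\]
Integrate against the invariant measure $\nu|_Y$. The first term gives $j\int_Y\epsilon\,d\nu$. The second gives $o(j)$, because the law of $C(\phi_jy)$ does not depend on $j$ and the variables $L_j/j$ are uniformly integrable. So we may fix $j$ with
\begin{equation}\label{eq:positive}
\int_Yb_j\,d\nu>0 .
\end{equation}

\medskip\noindent\emph{Step 2: the contradiction.}
For $r>0$ define, on $R_\CC\setminus Y$,
\[
u(x)=\min\big(\log\dist(x,Y),\,-r\big),\qquad\psi_r(x)=\E\,u(\phi_jx)-u(x).
\]
These functions are continuous and $K$-invariant, and $|\psi_r|\leq\E L_j$. The sum defining $\int\psi_r\,d\nu_T$ telescopes. Since $u\leq0$,
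\[
\int\psi_r\,d\nu_T\leq-\frac1T\sum_{i=0}^{j-1}\E\,u(\phi_i\rho)\longrightarrow0 .
\]
Extend $\psi_r$ to $Y$ by the constant $\E L_j$, and let $\underline\psi_r$ be the lower semicontinuous envelope. Then $\int\underline\psi_r\,d\nu\leq0$.

Let $x_i\in R_\CC\setminus Y$ converge to $y\in Y'$, and let $y_i$ be a nearest point of $Y$ to $x_i$. Along a subsequence, $(x_i-y_i)/|x_i-y_i|$ converges to a unit vector $v$ normal to $Y$. It lies in $\Zpar_y$, because both $x_i$ and $y_i$ lie in $R_\CC$. For each $\phi\in\tG$,
\[
\frac{\dist(\phi x_i,Y)}{\dist(x_i,Y)}\longrightarrow|D\phi\,v| .
\]
By dominated convergence, $\underline\psi_r\geq b_j$ on $Y'$. Outside $Y$, the functions $\underline\psi_r=\psi_r$ tend boundedly to zero as $r\to\infty$. Hence $\int_Yb_j\,d\nu\leq0$, contradicting \eqref{eq:positive}. So $\nu$ is diffuse on $Z$.

\medskip\noindent\emph{Step 3: the limit.}
Let $Z'$ be as in Proposition~\ref{prop:twists}. It contains $\rho$, since its complement is a proper invariant algebraic subset of $Z$. Let $O_\rho$ be the union of the connected components of $Z'$ which meet the orbit of $\rho$. These components are semialgebraic, finite in number, and permuted transitively.

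The measure $\nu$ is carried by $\overline{O_\rho}\cap Z'=O_\rho$. By Proposition~\ref{prop:twists}(2), $O_\rho$ carries only one diffuse invariant probability measure, and it has a smooth positive density. Call it $\nu_\rho$. All limit points of $\nu_T$ equal $\nu_\rho$, so $\nu_T\to\nu_\rho$.

The orbit of $\rho$ lies in $O_\rho$, and its closure contains the support $\overline{O_\rho}$ of $\nu_\rho$. This identifies the orbit closure. Finally, an ergodic stationary measure is the limit of the averages \eqref{eq:averages} for almost every starting point, so it is one of the $\nu_\rho$.
\end{proof}

\end{document}
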